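# Bott periodicity for spaces of positive scalar curvature metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal R^+(M)[\mathbb B^{-1}]$ be the space of positive scalar curvature metrics on a closed $d$-manifold $M$, stabilized by products with the Bott manifold $\mathbb B$. We prove that its $k$th homotopy group is Stolz's bordism group $R_{d+k+1}$ with $\mathbb B$ inverted. It follows that this space is an $8$-periodic infinite loop space, whose homotopy type depends only on the tangential $2$-type of $M$ and on $d \bmod 8$. It also follows that the index difference computes its homotopy groups if and only if Stolz's conjecture on concordance classes holds. The proof rests on a way to pull back psc metrics on $M\times\mathbb R^k$ along suitable maps $N\to\mathbb R^k$.

We also study handle stabilization in dimension $4$. We show that after connected sum with enough copies of $S^2\times S^2$, the index difference is surjective in rational homology in any given range of degrees.

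## 1. Introduction

Up to concordance, the metrics of positive scalar curvature (psc) on a high-dimensional manifold are classified by a bordism group. No comparable description is known for the homotopy groups of the space $\mathcal R^+(M)$ of all psc metrics: index theory only bounds them from below. We show that after product stabilization, these homotopy groups are given by the same bordism groups. Let us first recall the classification.

Let $X$ be a compact connected manifold with tangential $2$-type $\theta$. We write $R_m(X)$ for the bordism group of compact $m$-dimensional $\theta$-manifolds with a psc metric on the boundary. Metrics on manifolds with boundary are always products near the boundary. Two psc metrics $g_0,g_1$ on $X^m$ with the same boundary values give a psc metric on $\partial(X\times[0,1])$, and hence a class $i(g_0,g_1)\in R_{m+1}(X)$.

**Classical Theorem** (Stolz [St, Theorem 1.1]; see also [RS, §5]). *Let $m\ge5$ and fix a psc metric $g_0$ on $X^m$. Then $g\mapsto i(g_0,g)$ is a bijection onto $R_{m+1}(X)$ from the set of concordance classes, relative to the boundary, of psc metrics with the same boundary values as $g_0$.*

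From now on, $M$ is a closed connected $d$-manifold with a psc metric $g_0$.

**Construction 1.1.** For a closed manifold $N$, the product map $\nu_N:\mathcal R^+(M)\to\mathcal R^+(M\times N)$ sends $g$ to $g+h$, where $h$ is a metric on $N$ with $\operatorname{scal}(h)>-\epsilon$ and $\epsilon$ is small. The space of such $h$ is weakly contractible, so $\nu_N$ is well defined up to homotopy [Eb25, §1]. We use this space to identify the basepoints $g_0+h$.

Let $\mathbb B$ be a $1$-connected spin $8$-manifold with $\hat A(\mathbb B)=1$ and a Ricci-flat metric $h_{\mathbb B}$ [Jo]. Following [ERW19], put
$$\mathcal R^+(M)[\mathbb B^{-1}]:=\operatorname{hocolim}\bigl(\mathcal R^+(M)\to\mathcal R^+(M\times\mathbb B)\to\mathcal R^+(M\times\mathbb B^2)\to\cdots\bigr),$$
where the maps add $h_{\mathbb B}$. All these manifolds have the same $2$-type. We put $R_m(M)[\mathbb B^{-1}]:=\operatorname{colim}_j R_{m+8j}(M)$.

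A family of psc metrics on $M$, parametrized by $S^k$, gives a psc metric on $M\times S^k$ once the sphere is made large. Comparing it with the constant family defines the *suspension*
$$\sigma:\pi_k(\mathcal R^+(M),g_0)\to R_{d+k+1}(M).$$
For $k=0$, injectivity of $\sigma$ is the statement that concordance implies isotopy. For $k>0$, surjectivity would mean that every psc metric on $M\times D^k$ with standard boundary values is concordant to one that is sliced by psc metrics on $M$.

**Theorem A.** *For every $k\geq0$, suspension induces a bijection*
$$\pi_k\bigl(\mathcal R^+(M)[\mathbb B^{-1}],g_0\bigr)\xrightarrow{\ \cong\ }R_{d+k+1}(M)[\mathbb B^{-1}].$$
*For $k\ge1$ it is an isomorphism of groups.*

There is no hypothesis on the dimension, the fundamental group or the existence of a spin structure. The theorem has the following consequences for the space itself.

**Theorem B.**

1. *For each $1$-connected closed spin manifold $P^m$ with $m\geq 2$, there is a weak equivalence $\Omega^m\bigl(\mathcal R^+(M)[\mathbb B^{-1}]\bigr)\simeq\mathcal R^+(M\times P)[\mathbb B^{-1}]$.*
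2. *There is a weak equivalence $\Omega^8\bigl(\mathcal R^+(M)[\mathbb B^{-1}]\bigr)\simeq\mathcal R^+(M)[\mathbb B^{-1}]$. In particular, $\mathcal R^+(M)[\mathbb B^{-1}]$ is an infinite loop space.*
3. *The weak homotopy type of $\mathcal R^+(M)[\mathbb B^{-1}]$ depends only on the tangential $2$-type of $M$ and on $d\bmod 8$.*

Let us compare this with earlier work. Botvinnik, Ebert and Randal-Williams [BERW], [ERW19] obtained lower bounds for the stable and unstable homotopy groups from the index difference. In [ERW22], infinite loop structures were found on certain unions of path components of spaces of psc metrics, and §9 of that paper explores what would follow if concordance implied isotopy. Hertl [He] constructed a space of concordances through which the index difference factors. To our knowledge, neither the homotopy groups of the stable space nor its periodicity were known.

Suppose that $M$ is spin with fundamental group $\pi$. Stolz defined an index map $\Theta:R_m(M)\to KO_m(C^*_r\pi)$ and conjectured that it becomes an isomorphism when $\mathbb B$ is inverted [RS, §5]. The composite $\Theta\circ\sigma$ is the index difference in the form given by Gromov and Lawson; for the comparison with Hitchin's form, see [Eb17], [Bu], [He]. Theorem A immediately gives:

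**Corollary 1.2.** *For spin $M$, the index difference*
$$\pi_k\bigl(\mathcal R^+(M)[\mathbb B^{-1}]\bigr)\to KO_{d+k+1}(C^*_r\pi)$$
*is bijective for all $k$ if and only if Stolz's conjecture holds for $\pi$. The same is true for injectivity and for surjectivity separately.*

Thus all higher homotopy groups of the stable space are governed by a question about single metrics up to concordance.

Theorem A follows from a statement with a fixed number of factors, which need not be Bott manifolds.

**Theorem C.** *Let $d\ge5$ and $k\geq 0$. Let $N^n=N_1\times\dots\times N_l$ be a product of closed connected manifolds, each of dimension at least $5$.*

1. *If $l\ge k$, then for each $\xi\in R_{d+k+1}(M)$, the class $\xi\times[N]\in R_{d+n+k+1}(M\times N)$ is the suspension of an element of $\pi_k(\mathcal R^+(M\times N))$.*
2. *If $l\ge k+1$, then $(\nu_N)_*$ annihilates each $x\in\pi_k(\mathcal R^+(M),g_0)$ with $\sigma(x)=0$.*

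Our starting point was Ebert's paper [Eb25]. He showed that Ruberman's concordant metrics on $4$-manifolds [Ru] become isotopic after product with any closed manifold of positive dimension, and that the higher homotopy classes of Auckly and Ruberman [AR] vanish rationally. His method applies to families that come from diffeomorphisms. Theorem C needs a larger $N$, but it applies to all families and it is integral.

The other stabilization discussed in [Eb25] is connected sum with $S^2\times S^2$ in dimension $4$. The classes found in [Ru], [AR] and, recently, on $S^4$ by Kang, Park and Taniguchi [KPT] are detected by gauge theory. Our last result shows that $4$-manifolds also carry the index-theoretic classes familiar from high dimensions.

**Theorem D.** *Let $M$ be a closed connected spin $4$-manifold with a psc metric, and let $j\geq 0$. For all large $k$, the index difference*
$$\mathcal R^+\bigl(M\sharp k(S^2\times S^2)\bigr)\to\Omega^{\infty+5}KO\simeq \mathrm{Sp}$$
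*is surjective on rational homology in degrees at most $j$.*

This is a homological version, in dimension $4$, of the main theorem of [BERW], which concerns dimensions at least $6$. Since the index difference is compatible with handle stabilization and with Bott stabilization [BERW], [ERW19], neither stabilization cancels these classes.

We do not compute Stolz's groups, and we do not decide whether $\sigma$ is bijective without stabilization. The bound on the dimension of $N$ is not claimed to be optimal.

## 2. Suspension of families

### 2.1. Slowly varying metrics

Let $(Z,G)$ be a Riemannian manifold, and let $a$ be a smooth map from $Z$ to the space of metrics on a closed manifold $Y$. The metric $G+a$ on $Z\times Y$ has scalar curvature
$$\operatorname{scal}(G)+\operatorname{scal}(a)-\operatorname{tr}(a^{-1}\Delta_Ga)+\tfrac34|a^{-1}da|^2-\tfrac14|\operatorname{tr}(a^{-1}da)|^2. \tag{2.1}$$
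Here $d$ and $\Delta_G=\operatorname{tr}\nabla^2$ differentiate along $Z$. The last three terms are small when the first two derivatives of $a$ are small. In particular, isotopic psc metrics are concordant.

We use the following standard properties of Stolz's invariant, which follow from its definition.

- *Additivity:* $i(g_0,g_2)=i(g_0,g_1)+i(g_1,g_2)$.
- *Isotopy invariance* in both arguments.
- *Excision:* if two metrics agree outside a codimension $0$ submanifold and are products near its boundary, their invariant is that of their restrictions.
- *Products:* $i(g_0+h,g_1+h)=i(g_0,g_1)\times[N]$ for a metric $h$ on $N$ such that both sums are psc.

For a spin manifold $P$, the product $M\times P$ is a $\theta$-manifold, and we take invariants of metrics on it in $R_*(M)$. Spheres carry the bounding spin structure.

### 2.2. Compactly supported metrics

A psc metric $G$ on $M\times\mathbb R^k$ is *compactly supported* if it equals $G_0:=g_0+dx^2$ outside a compact set. A *nullconcordance* of $G$ is a psc metric on $M\times\mathbb R^k\times\mathbb R$ which equals

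- $G+dt^2$ for $t\ll0$, and
- $G_0+dt^2$ for $t\gg0$ and for $|x|\gg0$.

For $k=0$, put $i(G):=i(g_0,G)$. For $k\ge1$, fix a metric $e_D$ on $D=\{|x|\le2\}\subset\mathbb R^k$ which is Euclidean on the unit ball and a product near $\partial D$. For large $r$, the metric $g_0+r^2e_D$ is psc and contains the product of $(M,g_0)$ with a flat ball of radius $r$. Inserting $G$ there gives a psc metric $G_D$ on $M\times D$. We put
$$i(G):=i(g_0+r^2e_D,G_D)\in R_{d+k+1}(M).$$
By excision this can be computed in the double $M\times S^k$. It is therefore independent of $r$ and invariant under compactly supported isotopies.

**Lemma 2.2.** *Let $d+k\ge5$. Each element of $R_{d+k+1}(M)$ is of the form $i(G)$. If $i(G)=0$, then $G$ has a nullconcordance.*

*Proof.* For $k=0$ this is the Classical Theorem, so let $k\geq 1$. Extend $e_D$ to a metric $e'$ on $\mathbb R^k$ which is Euclidean outside a compact set. Let $e_t$ be the linear path from $e'$ to $dx^2$. It is constant on the unit ball and near infinity. Take $r$ so large that all $g_0+r^2e_t$ are psc.

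Extending by $g_0+r^2e'$ and rescaling the coordinates turns metrics and concordances on $M\times D$ into compactly supported ones. Via $e_t$, the extension of $g_0+r^2e_D$ is isotopic to $G_0$, and the extension of $G_D$ is isotopic to $G$. By additivity and excision, extension preserves the invariant. Both claims now follow from the Classical Theorem for $M\times D$. ∎

### 2.3. The suspension map

Represent a class in $\pi_k(\mathcal R^+(M),g_0)$ by a smooth map $x\mapsto g_x$ on $\mathbb R^k$ which equals $g_0$ outside a compact set. By (2.1), the metric
$$\Sigma_\lambda g:=g_{x/\lambda}+dx^2$$
is psc for large $\lambda$, and it is compactly supported. We define $\sigma[g]:=i(\Sigma_\lambda g)$. By isotopy invariance, $\sigma$ is well defined and compatible with change of basepoint along paths. The product property gives
$$\sigma\bigl((\nu_N)_*x\bigr)=\sigma(x)\times[N]. \tag{2.3}$$

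**Lemma 2.4.** *Let $(P^k,e)$ be a closed Riemannian spin manifold, $k\ge 1$, and let $D\subset P$ be an oriented disc. Let $g,g':P\to\mathcal R^+(M)$ be smooth families which agree outside $D$. Assume that $g'=g_0$ on $D$ and that $g=g_0$ near $\partial D$. Then, for large $r$,*
$$i(g'_y+r^2e,\ g_y+r^2e)=\sigma[g|_D].$$

*Proof.* By (2.1) and isotopy invariance, the left side does not depend on $e$ when $r$ is large. After an isotopy of $g$, we may assume that $g|_D$ is constant outside the unit ball. Choose $e$ to restrict to $e_D$ and apply excision. ∎

Together with additivity, this shows that $\sigma$ is a homomorphism for $k\ge1$.

## 3. Pulling back psc metrics

Let $X$ be the product of a closed manifold with a Euclidean space, and fix a product metric $\bar g$ on it. A set $\mathcal S$ of metrics on $X$ is *bounded* if there is $\Lambda\geq1$ with
$$\Lambda^{-1}\bar g\le G\le\Lambda\bar g,\qquad|\bar\nabla G|\le \Lambda,\qquad |\bar\nabla^2G|\le\Lambda\qquad\text{for all }G\in\mathcal S.$$
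Scalar curvature is uniformly bounded on a bounded set.

**Construction 3.1.** Let $G$ be a metric on $X\times\mathbb R^k$, and write $G=E+du^2$, where $u$ is the coordinate on $\mathbb R^k$. Let $(N,h)$ be closed, and let $\phi:N\to\mathbb R^k$ be smooth with $\phi^*du^2\le h$. On $X\times N$, put
$$G^{h,\phi}:=(\mathrm{id}\times\phi)^*E+h=(\mathrm{id}\times\phi)^*G+(h-\phi^*du^2).$$
If $\Lambda^{-1}(\bar g+du^2)\le G\le\Lambda(\bar g+du^2)$, the second expression gives
$$\Lambda^{-1}(\bar g+h)\le G^{h,\phi}\le\Lambda(\bar g+h).$$
Hence $G^{h,\phi}$ is a metric. For fixed $(h,\phi)$, the construction takes bounded sets to bounded sets.

The next result is the geometric input for Theorems A, B and C. It involves no boundary conditions, which is why it can be iterated.

**Proposition 3.2.** *Let $\mathcal S$ be a bounded set of metrics on $X\times\mathbb R^k$ with $\operatorname{scal}\ge c>0$, and let $\epsilon>0$. Let $N=N_1\times\dots\times N_k$, where each $N_i$ is closed of dimension at least $5$. Then there are a metric $h$ on $N$ and a smooth map $\phi:N\to\mathbb R^k$ with $\phi^*du^2\le h$ such that*
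$$\operatorname{scal}(h)>-\epsilon\qquad\text{and}\qquad\operatorname{scal}(G^{h,\phi})>c-\epsilon\quad\text{for all }G\in\mathcal S.$$

*Proof.* We first treat $k=1$. Let $n=\dim N\ge5$.

*Step 1: splitting $N$.* Choose a handle decomposition ordered by index. Let $N_-$ be the union of the handles of index at most $2$, let $N_+$ be the closure of its complement, and let $Y$ be their common boundary. Viewing the handles of $N_+$ upside down, we see that both $N_\pm$ are built from handles of index at most $n-3$.

By the theorem of Carr and Gajer [Ca], [Ga] (see also [Wal]), such a handlebody has a psc metric which is a product near the boundary. Let $h_\pm$ be such metrics on $N_\pm$. Their boundary values $a_\pm$ are psc metrics on $Y$. They need not be isotopic or concordant.

*Step 2: the function.* Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For $L\geq1$, define $f_L:\mathbb R\to\mathbb R$ by
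$$f_L(0)=0,\qquad f_L'(t)=\chi(|t|-L).$$
Then $f_L(t)=t$ for $|t|\le L$, and $f_L$ is locally constant for $|t|\ge L+1$. Its derivatives are bounded independently of $L$. Hence the metrics
$$G_L:=(\mathrm{id}\times f_L)^*G+(1-f_L'^2)\,dt^2\qquad(G\in\mathcal S,\ L\geq1)$$
on $X\times\mathbb R$ form a bounded set. Choose $C>0$ with $\operatorname{scal}(G_L)\ge-C$ for all of them.

For $\pm t\ge L+1$, the metric $G_L$ is the product of $dt^2$ with the restriction of $G$ to a slice $X\times\{u\}$. So these restrictions also have scalar curvature at least $-C$.

*Step 3: the metric.* Choose $\delta>0$ so small that $\operatorname{scal}(\delta^2h_\pm)\ge C+c$. Then also $\operatorname{scal}(\delta^2a_\pm)\ge C+c$.

Choose a smooth path $a_s$, $s\in\mathbb R$, of metrics on $Y$ with
$$a_s=\delta^2a_\pm\ \text{ for }\pm s\ge1,\qquad\operatorname{scal}(a_s)>-\epsilon/2\ \text{ for all }s.$$
To obtain it, scale $\delta^2a_-$ up by a large factor, move linearly to a large multiple of $a_+$, and scale down again. None of $C$, $\delta$ and $a_s$ depends on $L$.

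Write $N=N_-\cup\bigl(Y\times[-L-2,L+2]\bigr)\cup N_+$, and define
$$h:=\delta^2h_-\ \cup\ (a_{t/L}+dt^2)\ \cup\ \delta^2h_+.$$
Let $\phi$ equal $f_L(t)$ on the cylinder and be constant on each of $N_\pm$. Then $\phi^*du^2\le h$.

*Step 4: the curvature.* There are three regions.

- Over $N_\pm$, the metric $G^{h,\phi}$ is the product of $\delta^2h_\pm$ with a slice of $G$. Its scalar curvature is at least $c$.
- Over $\pm t\ge L$, it is the product of $\delta^2a_\pm$ with $G_L$. Its scalar curvature is again at least $c$.
- Over $|t|\le L$, it is $G+a_{t/L}$.

In the third region, apply (2.1) with base $(X\times\mathbb R,G)$. Since $\mathcal S$ is bounded, $|dt|_G$ and $|\Delta_Gt|$ are uniformly bounded. The last three terms of (2.1) are therefore $O(1/L)$, uniformly in $G$. For large $L$, the scalar curvature exceeds $c-\epsilon$. The same formula with base $(\mathbb R,dt^2)$ gives $\operatorname{scal}(h)>-\epsilon$. This proves the case $k=1$.

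*Step 5: induction on $k$.* Apply the case $k=1$ to the last coordinate, with $X\times\mathbb R^{k-1}$ in place of $X$ and $\epsilon/2$ in place of $\epsilon$. We may assume $\epsilon<c$. We obtain $(h_k,\phi_k)$ on $N_k$.

The metrics $G^{h_k,\phi_k}$ form a bounded set on $(X\times N_k)\times\mathbb R^{k-1}$, with scalar curvature greater than $c-\epsilon/2$. The inductive hypothesis, again with $\epsilon/2$, gives $(h',\phi')$ on $N_1\times\dots\times N_{k-1}$. Finally,
$$\bigl(G^{h_k,\phi_k}\bigr)^{h',\phi'}=G^{\,h'+h_k,\ (\phi',\phi_k)}$$
by the first formula in Construction 3.1. ∎

## 4. Proofs of Theorems A, B and C

### 4.1. Proof of Theorem C

Additional factors can be handled by (2.3) and $\nu_{N'\times N''}\simeq\nu_{N''}\nu_{N'}$. So we assume $l=k$ in (1) and $l=k+1$ in (2).

*Proof of (2).* Write points of $\mathbb R^{k+1}$ as $u=(u',u_{k+1})$. Let $g$ represent a class with $\sigma[g]=0$. After rescaling the parameter, (2.1) shows that the metrics
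$$g_{x'+su'}+du^2\qquad(x'\in\mathbb R^k,\ s\in[0,1]) \tag{4.1}$$
on $M\times\mathbb R^{k+1}$ have uniformly positive scalar curvature. By Lemma 2.2, $g_{u'}+(du')^2$ has a nullconcordance $G$. For $x\in\mathbb R^{k+1}$, let $G_x$ be the pullback of $G$ along $u\mapsto u+x$.

The metrics (4.1) and $G_x$ form a bounded set with scalar curvature at least some $c>0$. Apply Proposition 3.2 with $\epsilon<c$, and write $\phi=(\phi',\phi_{k+1})$. We get a family of psc metrics on $M\times N$,
$$H_x:=(G_x)^{h,\phi},\qquad x\in\mathbb R^{k+1}.$$
Since $\phi$ is bounded,
$$H_x=g_{x'+\phi'(y)}+h\quad\text{for }x_{k+1}\ll0,$$
$$H_x=g_0+h\quad\text{for }x_{k+1}\gg0\text{ and for }|x'|\gg0.$$
Here $y$ denotes the point of $N$. So the based family $x'\mapsto g_{x'+\phi'(y)}+h$ is nullhomotopic.

Applying Construction 3.1 to (4.1) gives the psc metrics $g_{x'+s\phi'(y)}+h$. They form a based homotopy from this family to $x'\mapsto g_{x'}+h$, which represents $(\nu_N)_*[g]$. ∎

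*Proof of (1).* For $k=0$ this is the Classical Theorem, so let $k\geq1$. By Lemma 2.2, we have $\xi=i(G)$ for a compactly supported psc metric $G=E+du^2$ on $M\times\mathbb R^k$. We will exchange its $\mathbb R^k$-directions with the parameter directions by a rotation, in the spirit of Atiyah's proof of Bott periodicity.

For $\vartheta\in[0,\pi/2]$ and $v\in\mathbb R^k$, consider the metric
$$\bigl(\mathrm{id}_M\times(\cos\vartheta\,u+\sin\vartheta\,x+v)\bigr)^*E+du^2+dx^2$$
on $(M\times\mathbb R^k_x)\times\mathbb R^k_u$. It is the pullback of the product of $G$ with a flat $\mathbb R^k$ under a Euclidean motion. These metrics therefore form a bounded set with scalar curvature at least some $c>0$. Apply Proposition 3.2 with $X=M\times\mathbb R^k_x$ and $\epsilon<c$. We use two families among the resulting psc metrics.

First take $\vartheta=0$. We obtain $H_v+dx^2$, where
$$H_v:=\bigl(\mathrm{id}_M\times(\phi+v)\bigr)^*E+h.$$
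So each $H_v$ is a psc metric on $M\times N$, and $H_v=g_0+h$ for large $|v|$. This defines a class $[H]\in\pi_k(\mathcal R^+(M\times N))$.

Next take $v=0$. We obtain the psc metrics
$$\Phi_\vartheta:=\bigl(\mathrm{id}_M\times(\cos\vartheta\,\phi+\sin\vartheta\,x)\bigr)^*E+h+dx^2$$
on $M\times N\times\mathbb R^k$. For $\vartheta$ in a compact subinterval of $(0,\pi/2]$, they equal $g_0+h+dx^2$ outside a fixed compact set. Since $\Phi_{\pi/2}=G+h$, it follows that
$$i(\Phi_\vartheta)=\xi\times[N]\qquad\text{for all }\vartheta\in(0,\pi/2].$$

Now put $\lambda=1/\sin\vartheta$. The metric $\Sigma_\lambda H$ is obtained from $\Phi_\vartheta$ by two changes: replace $\cos\vartheta$ by $1$, and delete from the pullback of $E$ all terms containing $dx$. The deleted terms carry a factor $1/\lambda$, and all derivatives of $E$ are bounded. Hence $\Phi_\vartheta-\Sigma_\lambda H\to0$ uniformly in $C^2$ as $\vartheta\to0$.

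The $\Phi_\vartheta$ form a bounded set with scalar curvature greater than $c-\epsilon$. So for small $\vartheta$, the linear path from $\Phi_\vartheta$ to $\Sigma_\lambda H$ is a compactly supported isotopy of psc metrics. We conclude that $\sigma[H]=\xi\times[N]$. ∎

### 4.2. Proof of Theorem A

By (2.3), the suspension maps induce a map
$$\operatorname*{colim}_j\pi_k\bigl(\mathcal R^+(M\times\mathbb B^j)\bigr)\to\operatorname*{colim}_jR_{d+8j+k+1}(M).$$
We may restrict to $j\ge1$, so that Theorem C applies to $M\times\mathb B^j$.

Part (1), with $N=\mathbb B^k$, shows that the map is surjective. Part (2), with $N=\mathbb B^{k+1}$, shows that only the trivial class maps to zero. For $k\geq1$ this gives injectivity. For $k=0$, two metrics with the same image in the colimit have vanishing relative invariant at some stage, by additivity. Apply (2) with one of them as the basepoint. ∎

### 4.3. Proof of Theorem B

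(1) Fix a metric $e$ on $P$ and a disc $D\subset P$. For $M'=M\times\mathbb B^j$, let $L(M')$ be the space of pairs $(g,r)$ with the following properties:

- $g:P\to\mathcal R^+(M')$ is smooth and equals the basepoint outside $D$;
- $r>0$, and $g_y+t^2e$ is psc on $M'\times P$ for all $t\ge r$.

By (2.1), each compact family of maps $g$ admits a common $r$. Thus forgetting $r$ gives a weak equivalence $L(M')\simeq\Omega^m\mathcal R^+(M')$. Define
$$\beta:L(M')\to\mathcal R^+(M'\times P),\qquad\beta(g,r)=g_y+r^2e.$$
Since $h_{\mathbb B}$ is scalar flat, $\beta$ commutes with stabilization, after moving the factor $P$ next to $M$. It induces a map
$$\Omega^m\bigl(\mathcal R^+(M)[\mathbb B^{-1}]\bigr)\simeq\operatorname*{hocolim}_jL(M\times\mathbb B^j)\longrightarrow\mathcal R^+(M\times P)[\mathbb B^{-1}].$$

We check that this map is bijective on $\pi_k$ at each basepoint $\omega\in L(M')$. After a deformation, $\omega$ is constant, with value the basepoint of $\mathcal R^+(M')$, on a smaller disc $D'\subset D$. The isomorphism $\pi_{m+k}(\mathcal R^+(M'))\cong\pi_k(L(M'),\omega)$ inserts a family $x$ into a disc in $D'\times S^k$. Lemma 2.4, applied to $P\times S^k$ (to $P$ if $k=0$), gives
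$$\sigma(\beta_*x)=\sigma(x).$$
As $P$ is $1$-connected and spin, $R_*(M\times P)=R_*(M)$. By Theorem A, both suspension maps become bijections onto $R_{d+m+k+1}(M)[\mathbb B^{-1}]$ in the colimit. Hence $\beta_*$ becomes a bijection as well.

(2) Take $P=\mathbb B$. The telescope of $M\times\mathbb B$ is a cofinal part of the telescope of $M$.

(3) Let $M$ and $M'$ be psc manifolds with the same $2$-type $\theta$ and with dimensions congruent modulo $8$. After multiplying one of them by Bott manifolds, they have the same dimension. By (1) and (2), we may replace them by $M\times S^8$ and $M'\times S^8$.

These two manifolds have $2$-connected $\theta$-structures, and both are nullbordant. So they are related by surgeries on spheres of dimension at least $2$ and codimension at least $3$; see [EF, Theorem 1.5] and its proof.

Consider one such surgery. By Chernysh's theorem [Ch], [EF, Theorem 1.2], restricting to metrics of standard form near a submanifold of codimension at least $3$ with trivial normal bundle does not change the weak homotopy type. Apply this to the products of the surgery sphere, and of the dual sphere, with $(\mathbb B^j,h_{\mathbb B}^j)$. The two resulting subspaces are homeomorphic, compatibly with stabilization. Therefore the two telescopes are weakly equivalent. ∎

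## 5. Proof of Theorem D

We follow the strategy of [BERW]. Its high-dimensional input is a rigidity property of the diffeomorphism action, which comes from the invertibility of surgeries. This is unavailable in dimension $4$, and we replace it by Lemma 5.1.

Let $M_k=\sharp^k(S^2\times S^2)$, and let $W_k$ be the complement of an open disc in $M_k$. Let $X_k$ be the space of psc metrics on $W_k$ with round boundary, and let $G_k=\mathrm{Diff}_\partial(W_k)$. By Chernysh's theorem, capping with a torpedo metric is a $G_k$-equivariant weak equivalence $X_k\to\mathcal R^+(M_k)$.

Connected sum with the product of two round spheres defines a map $s:X_k\to X_{k+1}$. We realize it by gluing on a fixed psc metric on $([0,1]\times S^3)\sharp(S^2\times S^2)$, so that it is $G_k$-equivariant. We also write $s$ for the corresponding map $\mathcal R^+(M_k)\to\mathcal R^+(M_{k+1})$.

### 5.1. The action of diffeomorphisms

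**Lemma 5.1.** *Let $k\ge1$ and $f\in G_k$. There is an $l$ such that $s^l\circ f^*$ and $s^l$ induce the same map on $H_*(X_k)$.*

*Proof.* Let $\mathcal W\subset\pi_0(\mathrm{Diff}^+(M_{k+1}))$ be the subgroup of those $w$ for which $w^*\circ s$ and $s$ agree on homology. We show that $\mathcal W$ surjects onto the orthogonal group of the intersection form of $M_{k+1}$.

First, each automorphism of the intersection form of the last summand $S^2\times S^2$ is induced by an isometry of the product metric. Isotope this isometry to fix a disc. The resulting diffeomorphism $\rho$ preserves the isotopy class of the product metric. So $\mathrm{id}\sharp\rho\in\mathcal W$.

Second, $M_{k+1}$ is the result of surgery on a framed trivial circle $c\subset M_k=M_k\sharp S^4$. The mixed torpedo metric on
$$S^4=(S^1\times D^3)\cup(D^2\times S^2)$$
is isotopic to the round metric [Wal] and has standard form near $c$. Surgery turns it into a product metric on $S^2\times S^2$. Hence $s$ agrees with the Gromov–Lawson surgery map
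$$\mathcal R^+(M_k)\xleftarrow{\ \simeq\ }\mathcal R^+(M_k,c)\longrightarrow\mathcal R^+(M_{k+1}).$$
The middle space consists of the metrics of standard form near $c$. The left map is an equivalence because $c$ has codimension $3$.

For $\zeta\in H_2(M_k)$, Wall [Wa, Theorem 1] constructs an isotopy $\psi_t$ of $M_k$, starting at the identity, which drags $c$ around a sphere representing $\zeta$. The final map $\psi_1$ is the identity near $c$. It induces a diffeomorphism $w_\zeta$ of $M_{k+1}$, which acts on homology as the Eichler transformation associated with $\zeta$.

The map $\psi_1^*$ is homotopic to the identity on $\mathcal R^+(M_k)$. It therefore acts trivially on the homology of $\mathcal R^+(M_k,c)$. The surgery map intertwines $\psi_1^*$ and $w_\zeta^*$, so $w_\zeta\in\mathcal W$.

The Eichler transformations and the automorphisms of the last summand generate the orthogonal group; see [Wa, Theorem 2] and its proof. This proves the claimed surjectivity.

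Choose $w\in\mathcal W$ with the same action on homology as $f\sharp\mathrm{id}$, represented by a diffeomorphism that fixes the disc used for stabilization. A homologically trivial diffeomorphism of a closed $1$-connected $4$-manifold becomes isotopic to the identity after connected sum with enough copies of $S^2\times S^2$. This is due to Kreck [Kr] and Quinn [Qu], with a correction in [GGHKP]. So $f$ and $w$ become isotopic after stabilization. For large $l$, we obtain on homology
$$s^l\circ f^*=s^{l-1}\circ w^*\circ s=s^l.$$ ∎

### 5.2. Passage to the Madsen–Tillmann spectrum

Put $B_k=BG_k$ and $T_k=EG_k\times_{G_k}X_k$. Taking telescopes gives a homotopy fibre sequence
$$X_\infty\to T_\infty\to B_\infty.$$
By Lemma 5.1, $\pi_1(B_\infty)$ acts trivially on $H_*(X_\infty)$. We use two known results.

**(a)** The Madsen–Tillmann map $B_\infty\to\mathbf B:=\Omega^\infty_0\mathrm{MTSpin}(4)$ is acyclic. This is [GRW, Theorem 1.5], which includes dimension $4$.

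**(b)** There are classes $\beta_k\in KO^{-4}(B_k,T_k)$, relative to the projection $T_k\to B_k$, with the following properties.

- The class $\beta_{k+1}$ restricts to $\beta_k$.
- The restriction of $\beta_k$ to the fibre $(*,X_k)$ is the index difference.
- The image of $\beta_k$ in $KO^{-4}(B_k)$ is the family index. It is pulled back from the map $\mathbf B\to K:=\Omega^{\infty+4}KO$ defined by the $KO$-Thom class.

These classes are constructed in [BERW, §3 and §4.2] from the Dirac operator on $W_k$ with a cylindrical end. That construction makes no use of the dimension hypothesis of [BERW].

Let $F$ be the homotopy fibre of $T_\infty\to\mathbf B$, and let $A$ be that of $B_\infty\to\mathbf B$. There is a homotopy fibre sequence $X_\infty\to F\to A$. The space $A$ is acyclic by (a), and $\pi_1(A)$ acts trivially on $H_*(X_\infty)$. The Serre spectral sequence gives
$$H_*(X_\infty)\cong H_*(F). \tag{5.2}$$

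By Milnor's exact sequence, the $\beta_k$ are the restrictions of a single class in $KO^{-4}(B_\infty,T_\infty)$. By (a), this group equals $KO^{-4}(\mathbf B,T_\infty)$. We thus have a map $b:\mathbf B\to K$, together with a nullhomotopy of its composite with $T_\infty\to\mathbf B$. These data induce a map
$$q:F\to\Omega K=\Omega^{\infty+5}KO.$$
Up to sign, $q$ restricts to the index difference on each $X_k$, and to $\Omega b$ on $\Omega\mathbf B$.

By (a) and (b), $b$ has the same effect on rational homology as the map defined by the Thom class. Both spaces are infinite loop spaces, so it also has the same effect on rational homotopy. We have
$$\pi_{4m}(\mathbf B)\otimes\mathbb Q=H_{4m+4}(B\mathrm{Spin}(4);\mathbb Q)\qquad(m\geq 1),$$
and on this group the map is evaluation against $\hat A_{m+1}$, up to a nonzero factor. This class is nonzero in $H^*(B\mathrm{Spin}(4);\mathbb Q)$, because all even coefficients of $\frac{x/2}{\sinh(x/2)}$ are nonzero.

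Hence the loop map $\Omega b$ is surjective on rational homotopy groups. Since $\Omega K$ is connected, it is surjective on rational homology by the Milnor–Moore theorem. The same is then true of $q$. By (5.2), the map
$$\operatorname*{colim}_kH_*(X_k;\mathbb Q)\to H_*(\Omega^{\infty+5}KO;\mathbb Q)$$
induced by the index difference is surjective. The target is finite-dimensional in each degree. So in degrees at most $j$, the map is already surjective on $H_*(X_k;\mathbb Q)$ for all large $k$.

Finally, let $M$ be as in Theorem D. Connected sum with a fixed psc metric on $M$ gives a map $X_k\to\mathcal R^+(M\sharp M_k)$. It preserves the index difference by the additivity theorem of [BERW, §3]. This proves Theorem D. ∎
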